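# Nonuniqueness of Hölder continuous entropy solutions for generic multidimensional systems of conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider systems of conservation laws in $d\ge2$ space dimensions, with their entropies and involutions. Under an algebraic condition at one state, we construct Hölder continuous solutions near that state with prescribed entropy production. Uncountably many of them share the same initial datum. The condition holds for generic strictly hyperbolic systems of $n\ge2$ equations with a convex entropy. It also holds for relativistic fluids, for standard models of elastodynamics, and for irrotational isentropic flow.

The iteration alternates two steps. A Newton step uses linear control theory to turn an arbitrary error into a positive combination of radiation fluxes. A Nash step produces these fluxes with many weak, pairwise nonresonant waves.

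## 1. Introduction

A system of conservation laws in $d\ge2$ space dimensions has the form
$$\partial_tu+\operatorname{div}f(u)=0.\tag{1.1}$$
We study it on $I\times\mathbb T^d$, where $I$ is a time interval and $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. The unknown takes values near a state $\bar u\in\mathbb R^n$, and $f$ is a smooth map into $\mathbb R^{n\times d}$. We write $A(u,k)v=Df(u)[v]k$.

Many physical systems come with an involution
$$\mathcal C(\nabla)u=0,\tag{1.2}$$
such as a curl constraint. We allow any matrix $\mathcal C(k)$ that is linear in $k\in\mathbb R^d$, has constant rank for $k\neq0$, and satisfies
$$f(u)k\in H_k:=\ker\mathcal C(k)\qquad\text{for all }u,k.$$
Systems without an involution correspond to $\mathcal C=0$.

We also fix $n'\ge1$ companion laws. These are smooth maps $\eta,\psi$, with values in $\mathbb R^{n'}$ and $\mathbb R^{n'\times d}$, such that
$$D\psi(u)[v]k=D\eta(u)[A(u,k)v]\qquad\text{for }v\in H_k.\tag{1.3}$$
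Lipschitz solutions satisfy $\partial_t\eta(u)+\operatorname{div}\psi(u)=0$, as one sees by expanding $\nabla u$ in a Fourier series. The main case is that of a single convex entropy.

**Definition 1.1.** A continuous field $u$ is a *weak solution* if (1.1) and (1.2) hold in distributions. When $n'=1$, it is an *entropy solution* if also $\partial_t\eta(u)+\operatorname{div}\psi(u)\le0$.

Entropy conditions give uniqueness for scalar equations [15] and for small $BV$ solutions in one dimension [2]. They also give weak–strong uniqueness [6]. For multidimensional systems, $BV$ estimates generally fail [19], and no general well-posedness theory for weak solutions is known.

De Lellis and Székelyhidi [7] showed that bounded entropy solutions of the isentropic Euler equations are not unique. Riemann data were treated in [5] and dense sets of data in [1]. Building on the continuous convex integration of [8, 14], Giri and Kwon [9] constructed nonunique entropy solutions with Hölder exponent below $1/7$. Mao and Qu [17] recently reached the Onsager exponent $1/3$, without the entropy inequality.

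These constructions place the main oscillations in the shear waves of the fluid, which are linearly degenerate and move with the flow. A general system has no such waves. Continuous solutions are also known to be nonunique for certain one-dimensional systems [4] and in elastodynamics [18]. To our knowledge, the entropy inequality is not imposed in those works. In the opposite direction, solutions of general systems with Hölder exponent above $1/3$ satisfy their companion laws [11].

We show that nonuniqueness of continuous entropy solutions is the generic behavior in several dimensions. Collect all densities and fluxes in the matrix
$$Z(u)=\begin{pmatrix}u&f(u)\\ \eta(u)&\psi(u)\end{pmatrix},$$
which acts on space–time frequencies $\xi=(\tau,k)$. A small wave $a\,r\cos\theta$ changes the mean of $Z$ by about $\frac14a^2D^2Z(\bar u)[r,r]$. We call this matrix its radiation flux.

**Definition 1.2.** Let $k\ne0$, and let $r\in H_k$ be an eigenvector of $A(\bar u,k)|_{H_k}$ for a real, algebraically simple eigenvalue $\omega(k)$. We call $r$ a *curved polarization* if there is no neighborhood of $k$ on which the group velocity $\nabla\omega$ stays in an affine hyperplane.

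The system is *nondegenerate at $\bar u$* if, for every nonzero $\xi=(\tau,k)\in\mathbb C\times\mathbb R^d$, the vectors
$$DZ(\bar u)[v]\,\xi\quad(v\in H_k),\qquad D^2Z(\bar u)[r,r]\,\xi\quad(r\text{ curved})\tag{1.4}$$
span the complexification of $H_k\times\mathbb R^{n'}$.

Informally, the radiation fluxes must be able to drive every linear wave and, independently, to transport the entropy.

**Theorem 1.3.** *Suppose that the system is nondegenerate at $\bar u$. There are $\beta>0$ and $\varepsilon_*>0$ with the following property.*

*Let $I=[0,T]$ or $I=[0,\infty)$. Let $u_*$ be a Lipschitz solution on $I\times\mathbb T^d$ with $\|u_*-\bar u\|_{C^\beta}\le\varepsilon_*$, and let $\varepsilon>0$. For every $h:I\times\mathbb T^d\to\mathbb R^{n'}$ with sufficiently small $C^{1/2}$ norm, there is a family of weak solutions $u\in C^\beta(I\times\mathbb T^d)$ such that*
$$\|u-u_*\|_{C^\beta}\le\varepsilon,\qquad \partial_t\eta(u)+\operatorname{div}\psi(u)=\partial_th .$$
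*All members of the family have the same initial datum. On every interval $[0,T']\subset I$ with $T'>0$, uncountably many of them are distinct.*

Take $u_*=\bar u$ and $n'=1$. With $h=0$ we obtain nonunique global solutions that conserve entropy locally. With $\partial_th<0$ we obtain nonunique global solutions that dissipate entropy everywhere without any discontinuity.

To describe the generic case, recall Godunov's form of a system with a strictly convex entropy and no involution [6]. In an entropy variable $U$ that vanishes at $\bar u$, one has $u=\nabla G^0(U)$ and $f_i=\nabla G^i(U)$. The potentials are arbitrary, subject to $D^2G^0>0$.

**Theorem 1.4.** *The following systems are nondegenerate.*

**(a)** *Generic systems. Fix $n\ge2$ and Hessians $D^2G^\alpha(0)$, $0\le\alpha\le d$, for which the system is strictly hyperbolic. The system is then nondegenerate for all third derivatives $(D^3G^\alpha(0))_\alpha$ outside a closed set of measure zero.*

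**(b)** *The isentropic Euler equations with $p'>0$, and the barotropic relativistic Euler equations with $0<p'<1$, at any rest state away from vacuum.*

**(c)** *Three-dimensional isotropic elastodynamics at a stress-free state, with energy as the entropy. We require $\mu_L>0$, $\lambda_L+\mu_L>0$ and $\lambda_L+3\mu_L+\mathsf A+2\mathsf B\neq0$, where $\lambda_L,\mu_L$ are the Lamé constants and $\mathsf A,\mathsf B$ are Landau constants. This includes St. Venant–Kirchhoff and compressible neo-Hookean materials.*

**(d)** *Irrotational isentropic flow, with momentum and energy as companion laws, at a rest state where $p'>0$ and $2p'+\rho p''\ne0$.*

For $d=2$, strict hyperbolicity is itself generic, since multiple eigenvalues of symmetric matrices occur in codimension two. For $d\ge3$, one may use solutions that depend on two space variables. Thus the entropy criterion fails for generic systems of every size $n\ge2$ in every dimension $d\ge2$.

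Part (d) gives nonunique continuous entropy solutions of the isentropic Euler equations with zero vorticity.

**Remark 1.5.** Some nondegeneracy is necessary, since scalar equations and linear symmetric systems are well posed. Our exponent $\beta$ is small and depends on the system. We do not claim that the value $1/3$ can be reached in this generality.

### 1.1. Main difficulties and ideas of the proof

*The radiation fluxes do not span the space of errors.* For two equations in two dimensions they span only three directions. However, only the divergence of the error matters, and we may also add solutions of the forced linearized system. In Fourier variables this is a finite-dimensional control problem, and Definition 1.2 is exactly the Hautus test [12] for its controllability. Solving it gives the Newton step.

The use of the linearized equation to prepare the error follows Giri–Radu [10] and Mao–Qu [17]. The inclusion of the entropy flux among the errors follows [14, 9].

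*Genuinely nonlinear waves steepen.* The second harmonic of a wave is resonant, and it is as large as the radiation flux that the wave produces. We therefore split each wave into $N$ weak waves. Curvature lets us choose them pairwise nonresonant, so their mixed interactions can be removed by correctors, as in weakly nonlinear geometric optics [13]. Random phases, in the manner of Salem–Zygmund [20], then reduce the sum of the second harmonics by almost $N^{-1/2}$.

**Organization of the paper.** Section 2 states the iterative proposition and deduces Theorem 1.3. Section 3 solves the control problem. Sections 4 and 5 contain the Newton and Nash steps, which are combined in Section 6. Theorem 1.4 is proved in Appendix A.

## 2. The main iterative proposition

### 2.1. Notation and conventions

We translate so that $\bar u=0$. Replacing $(\eta,\psi)$ by $(\eta-D\eta(0)u,\ \psi-D\eta(0)f)$, we assume that $D\eta(0)=0$. This changes neither the hypothesis nor the conclusion.

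Write $X=(t,x)$ and $\partial=(\partial_t,\nabla)$. The norms $\|\cdot\|_0$ and $\|\cdot\|_\sigma$ are the supremum and Hölder norms on $\mathbb R\times\mathbb T^d$, taken componentwise. Constants $C$ depend only on the system and on $\bar u$.

For a matrix field $Y=(Y^0,Y')$ of the same shape as $Z$, with first column $Y^0$, set
$$\operatorname{Div}Y=\partial_tY^0+\operatorname{div}Y'.$$
The first $n$ entries of $Y^0$ form its *$u$-block*. An *error field* is a matrix field whose $u$-block vanishes.

Let $\Pi$ be the spatial Fourier multiplier given by orthogonal projection onto $H_k$. Let $\mathbb P$ act as $\Pi$ on the first $n$ components and as the identity on the last $n'$.

An operation is called *causal* if the restriction of its output to $\{t\le0\}$ depends only on the restriction of its input to that set.

Choose curved polarizations $r_1,\dots,r_J$, with unit wave vectors $k_1,\dots,k_J$, whose radiation fluxes span those of all curved polarizations. By simplicity, the eigenvalues and eigenvectors extend smoothly to $\omega_j(u,k)$ and $r_j(u,k)\in H_k$ for $(u,k)$ near $(0,k_j)$. The function $\omega_j(0,\cdot)$ is analytic. Set
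$$\xi_j(u,k)=(-\omega_j(u,k),k),\qquad Q_j(u)=\tfrac14D^2Z(u)[r_j(u,k_j),r_j(u,k_j)].$$
The $u$-block of each $Q_j$ is zero.

### 2.2. Parameters and inductive assumptions

Let $\nu\ge1$ be the exponent in Lemma 5.1, which depends only on the system. Define
$$\kappa=\frac1{8\nu+8},\qquad b=1+\frac\kappa6,\qquad K=\frac{24}\kappa,\qquad\beta=\frac{\kappa}{24(K+5)},\qquad\delta_q=\delta_0^{\,b^q}.$$
The constant $\varepsilon_0>0$ is fixed in Proposition 4.1. The number $\delta_0$ is chosen last and is small.

Fix a bounded continuous matrix field $Z_*$. At stage $q$ we have a field $u_q$ satisfying (1.2) and an error field $E_q$ such that
$$\mathbb P\operatorname{Div}\big(Z(u_q)+E_q\big)=\mathbb P\operatorname{Div}Z_*,\tag{2.1}$$
$$\|u_q\|_\beta\le\varepsilon_0-\delta_q^{1/4},\qquad\|E_q\|_\beta\le\varepsilon_0\delta_q,\qquad\|u_q\|_{1/2}+\|E_q\|_{1/2}\le\delta_q^{-K}.\tag{2.2}$$

### 2.3. Main iterative proposition and proof of the main theorem

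**Proposition 2.1.** *Let $\delta_0$ be sufficiently small, and let $(u_q,E_q)$ be as above. There are two pairs $(u_{q+1}^\pm,E_{q+1}^\pm)$ that satisfy the same assumptions at stage $q+1$, together with*
$$\|u^\pm_{q+1}-u_q\|_\beta\le\delta_q^{1/3},\qquad\|u_{q+1}^\pm-u_q\|_0\le C\delta_q^{1/2}\log(1/\delta_q),\tag{2.3}$$
$$\|u_{q+1}^+(t)-u_{q+1}^-(t)\|_{L^2(\mathbb T^d)}\ge C^{-1}\delta_q^{1/2}\qquad\text{for }t\ge\delta_q.\tag{2.4}$$
*The two pairs agree for $t\le0$, and they depend causally on $(u_q,E_q)$.*

*Proof of Theorem 1.3.* Take $\varepsilon_*=\varepsilon_0/2$. Extend $u_*$ and $h$ to all times, independently of $t$ on each component of $\mathbb R\setminus I$. Let $E_0$ have first column $(0,h)$ and all other entries zero. Set $u_0=u_*$ and $Z_*=Z(u_*)+E_0$.

Choose $\delta_0$ so small that $\sum_q\delta_q^{1/3}\le\varepsilon$, $\delta_0^{1/4}\le\varepsilon_0/2$ and $\|u_*\|_{1/2}+1\le\delta_0^{-K}$. Then (2.1) and (2.2) hold at $q=0$ whenever $\|h\|_{1/2}$ is small enough.

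For a sequence of signs $\varsigma=(\varsigma_q)$, apply Proposition 2.1 repeatedly, using the sign $\varsigma_q$ at stage $q$. By (2.3), the fields $u_q$ converge in $C^\beta$ to a field $u^\varsigma$ with $\|u^\varsigma-u_*\|_\beta\le\varepsilon$. The limit satisfies (1.2), and
$$\mathbb P\operatorname{Div}\big(Z(u^\varsigma)-Z_*\big)=0.$$
Both $u^\varsigma$ and $u_*$ satisfy (1.2), and $f(u)k\in H_k$. Hence the projection $\mathbb P$ may be dropped. On $I$ this gives (1.1) and the prescribed production $\partial_th$.

By causality, all the fields $u^\varsigma$ agree for $t\le0$. Suppose that $\varsigma$ and $\varsigma'$ first differ at index $q$. For $t\ge\delta_q$, (2.3) and (2.4) give
$$\|u^\varsigma(t)-u^{\varsigma'}(t)\|_{L^2}\ge C^{-1}\delta_q^{1/2}-C\sum_{p>q}\delta_p^{1/2}\log(1/\delta_p)>0,$$
provided that $\delta_0$ is small. Given $T'$, fix the signs at the finitely many indices with $\delta_q\ge T'$ and vary the others. This yields uncountably many solutions that are distinct on $[0,T']$. ∎

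## 3. A causal right inverse of the linearized operator

For $y=(V,c)\in\mathbb R^n\times\mathbb R^J$, define
$$Ly=DZ(0)[V]+\sum_{j}c_jQ_j(0).$$
We write $L=(L^0,L')$ for its first column and its spatial part.

**Lemma 3.1.** *There is a causal linear operator $\mathcal G$, from error fields to fields $y=(V,c)$, such that $V$ satisfies (1.2) and*
$$\operatorname{Div}L(\mathcal GE)=\mathbb P\operatorname{Div}E,\qquad\|\mathcal GE\|_\sigma\le C_\sigma\|E\|_\sigma\quad(0<\sigma<1).$$

*Proof.* **The control system.** Since $D\eta(0)=0$, we have $L^0y=(V,\Lambda c)$ for a linear map $\Lambda:\mathbb R^J\to\mathbb R^{n'}$. Nondegeneracy at $k=0$ says that $\Lambda$ is onto. Fix a right inverse $\varrho$ of $\Lambda$, and set $S(V,e)=(V,\varrho e)$.

Fix a unit vector $k$, and let $Y_k$ be the complexification of $H_k\times\mathbb R^{n'}$. Every complex $y$ with $V\in H_k\otimes\mathbb C$ can be written uniquely as
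$$y=Sz+(0,\gamma),\qquad z\in Y_k,\quad\gamma\in\ker\Lambda.$$
Define $\mathbb Az=L'(Sz)k$ and $\mathbb B\gamma=L'(0,\gamma)k$. Both take values in $Y_k$, and
$$(Ly)(\tau,k)=(\tau+\mathbb A)z+\mathbb B\gamma.$$
By nondegeneracy, this map is onto $Y_k$ for every $\tau\in\mathbb C$.

Choose a nonzero function $\phi\ge0$ in $C_c^\infty(0,1)$, and consider the Gramian
$$\Gamma=\int_0^1\phi(t)\,e^{\mathrm it\mathbb A}\mathbb B\mathbb B^*e^{-\mathrm it\mathbb A^*}dt.$$
By analyticity in $t$, its kernel consists of the vectors $z$ with $\mathbb B^*e^{-\mathrm it\mathbb A^*}z=0$ for all $t$. This is an $\mathbb A^*$-invariant subspace of $\ker\mathbb B^*$. If it were nonzero, it would contain an eigenvector of $\mathbb A^*$. That vector would be orthogonal to the range of $(\tau+\mathbb A,\mathbb B)$ for some $\tau$, which is impossible. Hence $\Gamma$ is invertible.

Given $z_0\in Y_k$, solve
$$\dot z+\mathrm i\mathbb Az+\mathrm i\mathbb B\gamma=0,\qquad z(0)=z_0,\qquad\gamma(t)=-\mathrm i\phi(t)\mathbb B^*e^{-\mathrm it\mathbb A^*}\Gamma^{-1}z_0.$$
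Integrating $\frac d{dt}(e^{\mathrm it\mathbb A}z)$ shows that $z(t)=0$ for $t\ge1$. Define $\mathcal K(t,k)z_0=Sz(t)+(0,\gamma(t))$, and let $\mathcal K$ vanish on $Y_k^\perp$.

The spaces $Y_k$ depend smoothly on $k$. Therefore $\mathcal K$ is smooth on $[0,\infty)\times\mathbb S^{d-1}$, and it vanishes for $t\ge1$.

**The operator.** For $k\ne0$, extend $\mathcal K_k(t)=\mathcal K(|k|t,k/|k|)$ by zero to $t<0$. It satisfies
$$\partial_tL^0\mathcal K_k+\mathrm i(L'\mathcal K_k)k=\delta_{t=0}\,\mathbb P(k).$$
Let $E$ be an error field with first column $(0,e)$, and put $F=E'-L'(0,\varrho e)$. Define
$$\mathcal GE=(0,\varrho e)+\operatorname{Re}\sum_{k\in\mathbb Z^d\setminus\{0\}}e^{\mathrm ik\cdot x}\int_0^\infty\mathcal K_k(s)\,\mathrm i\widehat F(t-s,k)k\,ds.$$
This operator is causal, and its $V$ component satisfies (1.2). Since $\operatorname{div}L'(0,\varrho e)$ lies in the range of $\mathbb P$, we obtain
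$$\operatorname{Div}L(\mathcal GE)=(0,\partial_te)+\operatorname{div}L'(0,\varrho e)+\mathbb P\operatorname{div}F=\mathbb P\operatorname{Div}E.$$

**The estimate.** Split the sum smoothly into dyadic pieces $y_l$, with $|k|\sim2^l$. Each piece is a space–time convolution of $F$ with a kernel supported in $0\le s\le C2^{-l}$.

By scaling and Poisson summation, this kernel has $L^1_x$ norm at most $C2^l$. Its first derivatives in $(s,x)$, for $s>0$, have $L^1_x$ norm at most $C2^{2l}$. Thus its space–time $L^1$ norm is at most $C$. Its total variation, including the jump at $s=0$, is at most $C2^l$.

The kernel acts only on a Littlewood–Paley piece of $F$, whose size is at most $C2^{-l\sigma}\|E\|_\sigma$. Consequently,
$$\|y_l\|_0\le C2^{-l\sigma}\|E\|_\sigma,\qquad\|\partial y_l\|_0\le C2^{l(1-\sigma)}\|E\|_\sigma.$$
Summing in $l$ proves the Hölder bound. ∎

## 4. The Newton step

**Proposition 4.1.** *There is $\varepsilon_0>0$ with the following property. Let $0<\delta\le\varepsilon_0$. Let $u\in C^{1/2}$ satisfy (1.2), let $E\in C^{1/2}$ be an error field, and assume that*
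$$\|u\|_\beta\le\varepsilon_0,\qquad\|E\|_\beta\le\varepsilon_0\delta.$$
*Then there are fields $\hat u$ and $c=(c_j)$, depending causally on $(u,E)$, such that $\hat u$ satisfies (1.2) and*
$$\mathbb P\operatorname{Div}\Big(Z(\hat u)+\sum_jc_jQ_j(\hat u)\Big)=\mathbb P\operatorname{Div}\big(Z(u)+E\big),\tag{4.1}$$
$$\|\hat u-u\|_\beta\le\tfrac\delta2,\qquad\|c_j-\delta\|_\beta\le\tfrac\delta2,\qquad\|(\hat u,c)\|_{1/2}\le C\big(1+\|u\|_{1/2}+\|E\|_{1/2}\big).\tag{4.2}$$

*Proof.* For $y=(V,c')$, set
$$\mathcal N(u,y)=Z(u+V)-Z(u)+\sum_j(\delta+c_j')Q_j(u+V)-\delta\sum_jQ_j(0)-Ly.$$
Its $u$-block vanishes. Suppose that
$$y=\mathcal G\big(E-\mathcal N(u,y)\big).\tag{4.3}$$
Since the matrix $\delta\sum_jQ_j(0)$ is constant, Lemma 3.1 gives (4.1) with $\hat u=u+V$ and $c_j=\delta+c_j'$.

We solve (4.3) in the ball $\|y\|_\beta\le\delta/2$. First,
$$\|\mathcal N(u,0)\|_\beta=\delta\Big\|\sum_j\big(Q_j(u)-Q_j(0)\big)\Big\|_\beta\le C\varepsilon_0\delta.$$
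Next, $D_y\mathcal N$ is a smooth function of $(u,y,\delta)$ that vanishes at the origin. On the ball, its $C^\beta$ norm is therefore at most $C\varepsilon_0$. For small $\varepsilon_0$, the right side of (4.3) is a contraction of the ball into itself.

On the same ball,
$$\|\mathcal N(u,y)\|_{1/2}\le C\varepsilon_0\|y\|_{1/2}+C\big(1+\|u\|_{1/2}\big).$$
After decreasing $\varepsilon_0$, the Picard iterates starting from $0$ obey the last bound in (4.2) uniformly, and so does their limit. Every iterate is causal, hence the limit is causal. ∎

We also take $\varepsilon_0$ so small that all values of $\hat u$ lie in the neighborhood $\mathcal U$ of Lemma 5.1.

## 5. The Nash step

Write $\delta=\delta_q$, and let $(\hat u,c)$ be obtained from $(u_q,E_q)$ by Proposition 4.1. Then $\delta/2\le c_j\le3\delta/2$ and $\|(\hat u,c)\|_{1/2}\le C\delta^{-K}$. Set
$$N=\lceil\delta^{-\kappa}\rceil,\qquad\ell=\frac{2\pi}{\lceil\delta^{-2K-4}\rceil},\qquad\lambda=\delta^{-2K-6}.$$
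These parameters satisfy
$$N^{2\nu+2}\le C\delta^{-1/4},\qquad\lambda\ell\sim\delta^{-2},\qquad\lambda^\beta\le\delta^{-\kappa/12}.\tag{5.1}$$

### 5.1. Nonresonant waves, phases, and cutoffs

Let $P(u,\xi)=\det(\tau+A(u,k))$, where the determinant is taken on $\mathbb R^n$. Fix a compact symmetric set $\mathcal S\subset\mathbb R^{1+d}\setminus\{0\}$ that contains $\xi_j(u,k)$ for every $j$ and all $(u,k)$ near $(0,k_j)$.

**Lemma 5.1.** *There are $\nu\ge1$ and a neighborhood $\mathcal U$ of $0$ such that the following holds for all large $N$. Let $u\in\mathcal U$ and $1\le j\le J$. Given at most $3^{d+1}JN$ vectors $\xi'=(\tau',k')\in\mathcal S$, there is $k$ with $|k-k_j|<1/N$ such that*
$$|P(u,\xi_j(u,k)\pm\xi')|\ge N^{-\nu},\qquad|k\pm k'|\ge N^{-\nu}$$
*for all of them.*

*Proof.* Fix $\xi'\in\mathcal S$. We claim that the analytic function $k\mapsto P(0,\xi_j(0,k)+\xi')$ does not vanish identically near $k_j$.

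If it did, homogeneity would give $P(0,\xi_j(0,k)+s\xi')=0$ for all $(k,s)$ near $(k_j,1)$. Up to sign, the Jacobian of $(k,s)\mapsto\xi_j(0,k)+s\xi'$ is $\tau'+k'\cdot\nabla_k\omega_j(0,k)$. This is nonzero somewhere, because $r_j$ is curved. The polynomial $P(0,\cdot)$ would then vanish on an open set, although it is monic in $\tau$. This proves the claim.

Some directional derivative of this function, possibly of order zero, is therefore nonzero at $k_j$. By continuity and compactness of $\mathcal S$, we find an integer $e_0\geq1$, a constant $c_0>0$ and a neighborhood of $(0,k_j)$ with the following property. For each $\xi'\in\mathcal S$, one directional $k$-derivative of $P(u,\xi_j(u,k)+\xi')$, of order at most $e_0$, has modulus at least $c_0$ throughout that neighborhood.

We use the sublevel estimate [3]: if $|\phi^{(e)}|\ge c_0$ on an interval and $e\geq1$, then $|\{|\phi|<\epsilon\}|\le C_e(\epsilon/c_0)^{1/e}$. By Fubini's theorem, the excluded values of $k$ have total measure at most
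$$CN\big(N^{-\nu/e_0}+N^{-\nu d}\big).$$
For $\nu=e_0(d+2)$ and large $N$, this is less than the volume of a ball of radius $1/N$. ∎

**Lemma 5.2.** *Let $\delta$ be small, and let $\xi_1,\dots,\xi_N\in\mathcal S$. There are phases $\vartheta_1,\dots,\vartheta_N$ such that*
$$\Big|\sum_{l=1}^N\cos\big(e(\xi_l\cdot Y+\vartheta_l)\big)\Big|\le N^{1/2}\log N\qquad\text{for }e=1,2\text{ and }|Y|_\infty\le\lambda\ell.$$

*Proof.* Choose the phases independently and uniformly. At a fixed point $Y$, Hoeffding's inequality bounds the probability of exceeding $\frac12N^{1/2}\log N$ by $2\exp(-\frac18\log^2N)$. A grid of spacing $1/N$ in the cube has at most $N^C$ points. So some choice of phases works at all grid points. The sums are $CN$-Lipschitz in $Y$, which gives the bound everywhere. ∎

Cover $\mathbb R\times\mathbb T^d$ by the open cubes of half-side $\ell$ centered at the points $X_p=(t_p,x_p)$ of the lattice $\ell\mathbb Z^{1+d}$. Choose smooth cutoffs $\chi_p$, compactly supported in these cubes, with
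$$\sum_p\chi_p^2=1,\qquad|\partial^e\chi_p|\le C_e\ell^{-e}.$$
Put $u_p=\hat u(X_p)$. On the cube $p$ and its neighbors,
$$|\hat u-u_p|+|c-c(X_p)|\le C\delta^{-K}\ell^{1/2}\le C\delta^2.\tag{5.2}$$

In each cube we select $JN$ waves, indexed by $i=(p,j,l)$ with $1\le j\le J$ and $1\le l\le N$. We treat the time layers with even $t_p/\ell$ first and the odd layers afterwards. Within a layer we use a fixed order.

For the wave $i$, apply Lemma 5.1 at $u_p$ to all previously selected waves in cubes that meet the cube $p$. This gives a wave vector $k_i$. Set
$$\xi_i=\xi_j(u_p,k_i),\qquad r_i=r_j(u_p,k_i),\qquad\theta_i=\lambda\xi_i\cdot(X-X_p)+\vartheta_i.$$
For each $(p,j)$, the phases are supplied by Lemma 5.2. All selections follow one rule, fixed in advance.

The amplitudes are
$$a_i=\pm\big(c_j(X_p)/N\big)^{1/2}.$$
For the pair $(u^+_{q+1},E^+_{q+1})$ we always take the plus sign. For the other pair we take the minus sign exactly when $t_p\ge\ell$. The estimates below hold for both choices.

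The principal perturbation is
$$w=\sum_ia_i\chi_p\,r_i\cos\theta_i.$$
Since $r_i=r_j(u_p,k_j)+O(1/N)$, Lemma 5.2 gives
$$\|w\|_0\le C\delta^{1/2}\log N.\tag{5.3}$$

### 5.2. The perturbation and the new error

We define two families of oscillations $gM\cos\theta$. In each one, $M$ is a constant matrix and $\partial\theta=\lambda\xi$ for a constant $\xi=(\tau,k)$.

**Type I.** For each wave $i$ in a cube $p$, take
$$g=a_i\chi_p,\qquad\theta=\theta_i,\qquad\xi=\xi_i,\qquad v=r_i,\qquad M=DZ(u_p)[v].$$

**Type II.** Consider distinct waves $i,i'$ in cubes $p,p'$ that meet, with $i$ selected after $i'$. For each sign, take
$$g=\tfrac12a_ia_{i'}\chi_p\chi_{p'},\qquad\theta=\theta_i\pm\theta_{i'},\qquad\xi=\xi_i\pm\xi_{i'},$$
$$v=-\big(\tau+A(u_p,k)\big)^{-1}D^2f(u_p)[r_i,r_{i'}]k,\qquad M=DZ(u_p)[v]+D^2Z(u_p)[r_i,r_{i'}].$$

In Type II, Lemma 5.1 gives $|v|\le CN^\nu$. Moreover $v\in H_k$. Indeed, $D^2f[r_i,r_{i'}]k\in H_k$, and the invertible matrix $\tau+A(u_p,k)$ preserves $H_k$. For both types, the $u$-block of $M$ is $v$.

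**Lemma 5.3.** *Every oscillation satisfies $|M\xi|\le C\delta^2$.*

*Proof.* Let $Z_1$ denote the first $n$ rows of $Z$, and $Z_2$ the remaining rows. All derivatives are evaluated at $u_p$. The first $n$ entries of $M\xi$ vanish by construction.

Identity (1.3) says that
$$DZ_2[v]\xi=D\eta\,DZ_1[v]\xi\qquad(v\in H_k).\tag{5.4}$$
Thus $M\xi=0$ in Type I. Differentiating (5.4) in $u$, in an arbitrary direction $v'$, gives
$$D^2Z_2[v,v']\xi=D\eta\,D^2Z_1[v,v']\xi+D^2\eta\big[v',DZ_1[v]\xi\big].$$
Use this with $(v,\xi,v')=(r_i,\xi_i,r_{i'})$ and with $(r_{i'},\pm\xi_{i'},r_i)$. Add the two identities and (5.4) for the Type II vector $v$. The terms containing $D\eta$ sum to $D\eta$ applied to the first $n$ entries of $M\xi$, so they vanish. The last $n'$ entries of $M\xi$ are therefore
$$D^2\eta\big[r_{i'},DZ_1[r_i]\xi_i\big]\pm D^2\eta\big[r_i,DZ_1[r_{i'}]\xi_{i'}\big].$$
The first term is zero. The second is $O(|u_p-u_{p'}|)$, because $DZ_1(u_{p'})[r_{i'}]\xi_{i'}=0$. Now apply (5.2). ∎

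Let $\mathcal O=\sum gM\cos\theta$ be the sum of all the oscillations. Its $u$-block is $w+w'$, where $w'$ comes from Type II.

Set $\zeta=(0,k)/|k|^2$, so that $\zeta\cdot\xi=1$ and $|\zeta|\le CN^\nu$. Near any point there are at most $CN$ terms of Type I and $CN^2$ terms of Type II. Summing over these terms and using (5.1), we get
$$\sum\|g\|_0(1+|M|)(1+|\zeta|)\le C\big(N^{1/2}\delta^{1/2}+N^{2\nu+1}\delta\big)\le C\delta^{7/16},\tag{5.5}$$
$$\|w'\|_0\le CN^{\nu+1}\delta\le C\delta^{7/8}.\tag{5.6}$$
Each derivative of $g$ costs a factor $C\ell^{-1}$ in these bounds.

To make $\mathcal O$ divergence-free, put $\phi=g\sin\theta$ and define
$$\widetilde{\mathcal O}=\lambda^{-1}\sum\Big(M\,(\zeta\cdot\partial)\phi-(M\partial\phi)\otimes\zeta\Big).$$
Each summand has zero $\operatorname{Div}$. Expanding the derivatives yields
$$\widetilde{\mathcal O}-\mathcal O=\sum\Big(-g\cos\theta\,(M\xi)\otimes\zeta+\lambda^{-1}\sin\theta\,\big[M(\zeta\cdot\partial g)-(M\partial g)\otimes\zeta\big]\Big).$$
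By Lemma 5.3, (5.1) and (5.5), we have $\|\widetilde{\mathcal O}-\mathcal O\|_0\le\delta^2$.

It remains to enforce the involution. The $u$-block of $\widetilde{\mathcal O}$ is
$$W_0=\lambda^{-1}\sum v\,(\zeta\cdot\partial)\phi,$$
and we set $W=\Pi W_0$. Since $\mathcal C(k)v=0$,
$$\mathcal C(\nabla)W_0=\operatorname{div}\Theta,\qquad\Theta=\lambda^{-1}\sum\sin\theta\;\mathcal C(\nabla g)v\otimes\frac k{|k|^2}.$$
Here $\|\partial^e\Theta\|_0\le C\lambda^e\delta^{2+7/16}$ for $e\le2$.

The symbol of $1-\Pi$ is $\mathcal C(k)^\dagger\mathcal C(k)$. The pseudoinverse is smooth away from $k=0$, by the constant rank assumption. Hence $W_0-W$ is a spatial multiplier of order zero applied to $\Theta$. Such multipliers are bounded on $C^\beta(\mathbb T^d)$ and commute with $\partial$. It follows that
$$\|W-W_0\|_0+\lambda^{-1}\|\partial(W-W_0)\|_0\le C\lambda^\beta\delta^{2+7/16}\le\delta^2.$$

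Let $\widehat{\mathcal O}$ be $\widetilde{\mathcal O}$ with its $u$-block replaced by $W$. Since $\Pi(W-W_0)=0$, we have $\mathbb P\operatorname{Div}\widehat{\mathcal O}=0$. The preceding estimates give
$$\|\widehat{\mathcal O}-\mathcal O\|_0\le2\delta^2,\qquad\|\widehat{\mathcal O}\|_0+\lambda^{-1}\|\partial\widehat{\mathcal O}\|_0\le C\delta^{7/16}.\tag{5.7}$$
In particular, $W=w+w'+O(\delta^2)$. We now define
$$u_{q+1}=\hat u+W,\qquad E_{q+1}=Z(\hat u)+\sum_jc_jQ_j(\hat u)+\widehat{\mathcal O}-Z(u_{q+1}).\tag{5.8}$$
Then $u_{q+1}$ satisfies (1.2), and $E_{q+1}$ is an error field. By (4.1), equation (2.1) holds at stage $q+1$.

### 5.3. Estimate of the new error

**Lemma 5.4.** *For small $\delta$, we have $\|E_{q+1}\|_0\le\delta^{1+\kappa/3}$.*

*Proof.* Taylor's formula, (5.3) and (5.6) give
$$Z(u_{q+1})=Z(\hat u)+DZ(\hat u)[w+w']+\tfrac12D^2Z(\hat u)[w,w]+O(\delta^{5/4}).$$
Expand $w$ and $w'$, and replace $\hat u$ in each coefficient by the corresponding value $u_p$. By (5.2), this costs $O(\delta^2)$.

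The linear terms and the products of distinct waves add up to $\mathcal O$. Only the square of each individual wave remains. Thus
$$Z(u_{q+1})=Z(\hat u)+\mathcal O+\sum_i\tfrac14a_i^2\chi_p^2\,D^2Z(u_p)[r_i,r_i]\,(1+\cos2\theta_i)+O(\delta^{5/4}).$$
We have $\frac14D^2Z(u_p)[r_i,r_i]=Q_j(u_p)+O(1/N)$ and $a_i^2=c_j(X_p)/N$. The last sum is therefore
$$\sum_{p,j}\chi_p^2\,c_j(X_p)Q_j(u_p)\Big(1+\frac1N\sum_{l=1}^N\cos2\theta_{(p,j,l)}\Big)+O(\delta/N).$$
By Lemma 5.2, (5.2) and $\sum_p\chi_p^2=1$, this equals
$$\sum_jc_jQ_j(\hat u)+O\big(\delta N^{-1/2}\log N\big).$$
Substitution into (5.8), together with (5.7), gives
$$\|E_{q+1}\|_0\le C\delta N^{-1/2}\log N+C\delta^{5/4}\le\delta^{1+\kappa/3}.\qquad∎$$

## 6. Proof of the main iterative proposition

We use the two pairs defined by (5.8). They satisfy (1.2) and (2.1).

**The increments.** By (4.2), (5.1) and (5.7),
$$\|u_{q+1}-u_q\|_\beta\le\tfrac\delta2+C\lambda^\beta\delta^{7/16}\le\delta^{1/3}.$$
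The second bound in (2.3) follows from (4.2), (5.3) and (5.6). Since $\delta^{1/3}+\delta^{b/4}\le\delta^{1/4}$ for small $\delta$, the first bound in (2.2) propagates.

**The remaining inductive estimates.** From (5.7) and (5.8), and since $bK=K+4$,
$$\|u_{q+1}\|_{1/2}+\|E_{q+1}\|_{1/2}\le C\big(\delta^{-K}+\lambda^{1/2}\big)\le C\delta^{-K-3}\le\delta_{q+1}^{-K}.$$
Interpolation with Lemma 5.4 gives
$$\|E_{q+1}\|_\beta\le C\|E_{q+1}\|_0^{1-2\beta}\|E_{q+1}\|_{1/2}^{2\beta}\le C\delta^{1+\kappa/3-2\beta(K+5)}=C\delta^{1+\kappa/4}\le\varepsilon_0\delta_{q+1}.$$
Thus (2.2) holds at stage $q+1$.

**Separation.** For $t\ge\ell$, the two principal perturbations have opposite signs. Hence $u^+_{q+1}-u^-_{q+1}=2w+O(\delta^{7/8})$, where $w$ corresponds to the plus sign.

The nonoscillating part of $|w|^2$ is
$$\tfrac12\sum_ia_i^2\chi_p^2|r_i|^2\ge\delta/C.$$
Every other term has spatial frequency at least $\lambda N^{-\nu}/C$. After one integration by parts, their total integral over $\mathbb T^d$ is at most $CN^{\nu+1}\delta/(\lambda\ell)\le\delta^2$. Since $\ell\le\delta$, this proves (2.4).

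**Causality.** The Newton step is causal. In the Nash step, only cubes with $t_p\le0$ meet $\{t\le0\}$, and their amplitudes have the plus sign.

The selections in an even layer depend only on that layer. Those in an odd layer depend also on the two adjacent layers. Since $t_p=0$ is an even layer, all selections for $t_p\le0$ depend only on values of $(\hat u,c)$ at times $t\le0$. The projection $\Pi$ acts at fixed time. This completes the proof of Proposition 2.1. ∎

## Appendix A. Verification of nondegeneracy

We normalize $D\eta(\bar u)=0$. Let $(\varphi,s)$ annihilate all the vectors in (1.4), where $\varphi$ is a complex linear form on $H_k$ and $s\in\mathbb C^{n'}$. The first family gives
$$\varphi\circ\big(\tau+A(\bar u,k)\big)=0\quad\text{on }H_k.\tag{A.1}$$
We must show that $(\varphi,s)=0$. Below, $\mathsf n$ ranges over $\mathbb S^{d-1}$.

### A.1. Generic systems

In the absence of an involution, a change of dependent variable alters $D^2Z[r,r]$ by an element of the range of $DZ$. We may therefore test nondegeneracy in the variable $U$. Put
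$$G_e(\xi)=\sum_{\alpha=0}^d\xi_\alpha D^eG^\alpha(0),\qquad e=2,3.$$
The densities and fluxes of the entropy are $U\cdot\nabla G^\alpha-G^\alpha$. Identifying $\varphi$ with a vector, the two conditions become
$$G_2(\xi)\varphi=0,\qquad G_3(\xi)[\varphi,r,r]+s\,G_2(\xi)[r,r]=0\quad(r\text{ curved}).\tag{A.2}$$

We first show that the fastest waves are curved. By strict hyperbolicity, the largest eigenvalue $\omega$ is analytic on $\mathbb R^d\setminus\{0\}$. Suppose that $k'\cdot\nabla\omega$ is constant on an open set, with $k'\ne0$. It is then constant everywhere, and Euler's identity gives $\omega(-k')=-\omega(k')$. The largest and smallest eigenvalues in the direction $k'$ would coincide, which is impossible for $n\ge2$.

For the polarization $r$ of a fastest wave with group velocity $\nabla\omega$, we have
$$G_2(\xi)[r,r]=D^2G^0(0)[r,r]\,(\tau+k\cdot\nabla\omega).$$
Hence there are curved polarizations $r_0,\dots,r_d$ such that the linear map
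$$\xi\mapsto\big(G_2(\xi)[r_i,r_i]\big)_{i=0}^d$$
is invertible. In particular, the tensors $r_i\otimes r_i$ are linearly independent. Also, $\varphi=0$ in (A.2) implies $s=0$.

If $\varphi\ne0$, then $\xi$ is real and characteristic, and $\varphi$ is a multiple of a real null vector. Up to scaling, these pairs $(\xi,\varphi)$ form a compact manifold of dimension $d-1$.

For a fixed pair, the map from the third derivatives to $(G_3(\xi)[\varphi,r_i,r_i])_i$ is onto $\mathbb R^{d+1}$. This holds because every quadratic form is the derivative of a cubic form in the direction $\varphi$. Condition (A.2) forces the image to lie on a given line. It therefore confines the third derivatives to a linear subspace of codimension $d$.

These subspaces depend smoothly on $(\xi,\varphi)$. Their union over a compact $(d-1)$-dimensional manifold is closed and has measure zero. This proves (a).

### A.2. Fluids and elastic solids

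In each case of (b) and (c), the second component of $u$ is a vector $m\in\mathbb R^d$, the momentum or the velocity. We will find curved polarizations $r(\mathsf n)$, with speed $\mathsf c>0$, for which
$$D^2Z[r,r]\xi=\Big(0,\ \ \alpha_1k+\alpha_2(\mathsf n\cdot k)\mathsf n,\ \ \alpha_3(\tau+\mathsf c\,\mathsf n\cdot k)\Big),\qquad\alpha_2\alpha_3\ne0.\tag{A.3}$$

This suffices. If $k=0$, then (A.1) gives $\varphi=0$, and (A.3) gives $s=0$. Suppose that $k\ne0$, and let $\varphi_m$ be the $m$-component of $\varphi$. The part of the annihilation identity that is odd in $\mathsf n$ gives $s=0$. The even part shows that $(\mathsf n\cdot k)(\mathsf n\cdot\varphi_m)$ is constant on the sphere. It vanishes when $\mathsf n\perp k$, so $\varphi_m=0$.

Finally, apply (A.1) to the vectors $(0,m)$. In each system below, the first components of $A(\bar u,k)(0,m)$ fill the first factor of $H_k$. Hence $\varphi=0$.

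**Fluids.** For the isentropic Euler equations, $u=(\rho,m)$, the flux is $(m,\ m\otimes m/\rho+p(\rho)\mathrm{Id})$, and the entropy is the energy.

For relativistic fluids, let $e$ be the proper energy density, $\mathsf v$ the velocity, $\mathsf w=e+p(e)$, and $\mathsf g$ the Lorentz factor. The unknown is
$$u=(u_0,m)=(\mathsf w\mathsf g^2-p,\ \mathsf w\mathsf g^2\mathsf v).$$
The entropy is $\eta=-\mathsf s(e)\mathsf g$, where $\mathsf s>0$ and $\mathsf s'=\mathsf s/\mathsf w$. Up to cubic terms at the rest state, the flux is
$$\Big(m,\ \ p(u_0)\mathrm{Id}+\bar{\mathsf w}^{-1}\big(m\otimes m-\mathsf c^2|m|^2\mathrm{Id}\big)\Big).$$

In both cases $\mathsf c^2=p'$, and $D^2\eta(\bar u)$ is a positive multiple of $\operatorname{diag}(\mathsf c^2,\mathrm{Id})$. The sound waves $r=(1,\mathsf c\,\mathsf n)$ have the simple eigenvalue $\mathsf c|k|$, so they are curved. Differentiating (1.3) gives
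$$D^2\psi[r,r]k=D^2\eta[r,A(\bar u,k)r]=\mathsf c\,(\mathsf n\cdot k)\,D^2\eta[r,r].$$
Thus (A.3) holds, with $\alpha_2=2\mathsf c^2/\bar\rho$ or $\alpha_2=2\mathsf c^2/\bar{\mathsf w}$. This proves (b).

**Elastic solids.** Here $u=(F,m)$, and
$$\partial_tF=\nabla m,\qquad\partial_tm=\operatorname{div}D\Sigma(F),\qquad\operatorname{curl}F=0.$$
We have $H_k=\{(a\otimes k,m)\}$ for $k\neq0$. The entropy pair is
$$\eta=\tfrac12|m|^2+\Sigma(F),\qquad\psi=-D\Sigma(F)^Tm.$$
With $\mathsf E=\frac12(F^TF-\mathrm{Id})$, the stored energy has the expansion
$$\Sigma=\tfrac{\lambda_L}2(\operatorname{tr}\mathsf E)^2+\mu_L\operatorname{tr}\mathsf E^2+\tfrac{\mathsf A}3\operatorname{tr}\mathsf E^3+\mathsf B\operatorname{tr}\mathsf E\operatorname{tr}\mathsf E^2+\tfrac{\mathsf C}3(\operatorname{tr}\mathsf E)^3+O(|\mathsf E|^4).$$

At $\bar u=(\mathrm{Id},0)$, the pressure waves $r=(\mathsf n\otimes\mathsf n,-\mathsf c\,\mathsf n)$ have $\mathsf c^2=\lambda_L+2\mu_L>\mu_L$. They are therefore simple and curved. Direct differentiation gives $D^2\eta[r,r]=2\mathsf c^2$, $D^2\psi[r,r]=2\mathsf c^3\mathsf n$, and
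$$D^3\Sigma[\mathsf n\otimes\mathsf n,\mathsf n\otimes\mathsf n,\mathsf H]=(\lambda_L+2\mathsf B+2\mathsf C)\operatorname{tr}\mathsf H+2(\lambda_L+3\mu_L+\mathsf A+2\mathsf B)\,\mathsf n\cdot\mathsf H\mathsf n.$$
This is (A.3), and (c) follows.

For St. Venant–Kirchhoff materials, $\mathsf A=\mathsf B=0$. For a neo-Hookean energy $\frac{\mu_L}2|F|^2+\mathsf j(\det F)$, with $\mathsf j'(1)=-\mu_L$ and $\mathsf j''(1)>0$, the coefficient of $\mathsf n\cdot\mathsf H\mathsf n$ is $-2\mathsf j''(1)\neq0$.

### A.3. Irrotational flow

Let $u=(\rho,\mathsf v)$, and let $\mathsf h$ be the enthalpy, so that $\mathsf h'=p'/\rho$. The system is
$$\partial_t\rho+\operatorname{div}(\rho\mathsf v)=0,\qquad\partial_t\mathsf v+\nabla\big(\tfrac12|\mathsf v|^2+\mathsf h(\rho)\big)=0,\qquad\operatorname{curl}\mathsf v=0.$$
The companion laws are the momentum and energy balances of the Euler equations, so $n'=d+1$.

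At $(\bar\rho,0)$, the waves $r=(\bar\rho,\mathsf c\,\mathsf n)$ with $\mathsf c^2=p'(\bar\rho)$ are simple and curved. After normalization,
$$D^2Z[r,r]\xi=\Big(2\bar\rho\mathsf c\,\mathsf n\cdot k,\ \ (\mathsf c^2+\bar\rho^2\mathsf h'')k,\ \ 2\bar\rho\mathsf c\,(\tau+\mathsf c\,\mathsf n\cdot k)(\mathsf n,\mathsf c)\Big).$$

Suppose that $\varphi\ne0$. By (A.1), we have $k\neq0$ and $\tau=-\mathsf c\,\mathsf n_0\cdot k$, where $\mathsf n_0=\pm k/|k|$. Moreover, $\varphi$ is a nonzero multiple of $(\mathsf c/\bar\rho,\mathsf n_0)$. At $\mathsf n=\mathsf n_0$ the companion rows vanish, and the annihilation identity reduces to
$$(\mathsf n_0\cdot k)\big(3\mathsf c^2+\bar\rho^2\mathsf h''\big)=(\mathsf n_0\cdot k)\big(2p'+\bar\rho p''\big)=0.$$
This contradicts the hypothesis, so $\varphi=0$.

It follows that $(\tau+\mathsf c\,\mathsf n\cdot k)\,s\cdot(\mathsf n,\mathsf c)$ vanishes on the sphere. The first factor is a nonzero affine function. Since the sphere is connected and analytic, the second factor vanishes identically, and $s=0$. This proves (d).

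If the momentum components of $h$ are zero, Theorem 1.3 now yields irrotational weak solutions of the isentropic Euler equations with prescribed energy production. ∎
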